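# SLE₄ is the limit of the nodal lines of the mollified Gaussian free field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the zero level line of the Gaussian free field convolved with a smooth bump function converges in probability, as a curve, to the SLE₄ coupled with the field. The excursion sets at every level also converge, to a conformally invariant limit that does not depend on the bump function. Both results follow from a universality theorem for local regularisations of the field, whose proof needs no Markov property of the regularised field.

## 1. Introduction

Ivanov, Kang and Vasil'ev [IKV] ask which random curves can be regarded as "level lines" of the Gaussian free field (GFF). The field is only a distribution, so there, as in [D, WW, PW, LW], a level line is defined through a Markovian coupling. We show that the name can be taken literally: if one smooths the field, its ordinary level line converges to the coupled curve.

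Fix a smooth radial probability density $\rho$ supported in the unit disc $\mathbb D$, and put $\rho_\varepsilon=\varepsilon^{-2}\rho(\cdot/\varepsilon)$. Let $h$ be the zero-boundary GFF on $\mathbb H$, with covariance $\log|(z-\bar w)/(z-w)|$. Put
$$\lambda=\pi/2,\qquad u=\lambda-\arg z,\qquad H=h+u,\qquad H_\varepsilon=H*\rho_\varepsilon .$$
Let $\gamma$ be the Schramm–Sheffield level line of $H$. It is an SLE₄ from $0$ to $\infty$ and a measurable function of $h$ [SS2].

The convolution is defined only away from the boundary. Take any $\ell_\varepsilon\to0$ with $\ell_\varepsilon/\varepsilon\to\infty$, and let
$$D_\varepsilon=\{\operatorname{Im}z\ge\ell_\varepsilon,\ |z|\le1/\ell_\varepsilon\}.$$
The points $i\ell_\varepsilon$ and $i/\ell_\varepsilon$ split $\partial D_\varepsilon$ into a right arc $\partial_+$ and a left arc $\partial_-$. Colour $D_\varepsilon$ by the sign of $H_\varepsilon$, with boundary condition $\pm$ on $\partial_\pm$. Let $\gamma_\varepsilon$ be the interface from $i\ell_\varepsilon$ to $i/\ell_\varepsilon$. It consists of arcs of $\{H_\varepsilon=0\}$, pieces of $\partial_-$ where $H_\varepsilon\ge0$, and pieces of $\partial_+$ where $H_\varepsilon\le0$.

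**Theorem 1.** *As $\varepsilon\to0$, $\gamma_\varepsilon\to\gamma$ in probability, uniformly in the spherical metric up to reparametrisation.*

**Theorem 2.** *Let $H$ be a GFF with any harmonic mean on a simply connected domain $D\ne\mathbb C$, and let $s\in\mathbb R$. The set of quads crossed by $\{H*\rho_\varepsilon\ge s\}$ converges in probability in the Schramm–Smirnov quad-crossing space [SSm]. The limit $\omega(H)$ is a function of $H$ and does not depend on $\rho$. For each conformal map $f$ onto $D$, almost surely $\omega(H\circ f)=f^{-1}(\omega(H))$.*

Both follow from the universality statement in Theorem 3 below.

**Previous results.** Schramm and Sheffield proved convergence to SLE₄ for the discrete GFF on periodic triangulations [SS1]. They also proved convergence in probability for piecewise linear projections of $h$ [SS2]. Miller [Mi] treated Ginzburg–Landau surfaces, and a recent preprint [O] treats uniform Lipschitz surfaces. Aru, Lupu and Sepúlveda [ALS] treated metric graphs. All of these are nearest-neighbour models with an exact Markov property, which a mollified field does not have.

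For smooth Gaussian fields, box-crossing estimates and sharp thresholds are known [BG, MV, KST]. To my knowledge, convergence to SLE was not known for the nodal lines of any smooth Gaussian field. Flow lines ($\kappa\ne4$) and the conjectured SLE₆ limit for short-range fields are not treated here.

**Method.** We first show that the excursion sets of two regularisations agree up to a bounded shift of level, and then improve the shift to zero. This plan is borrowed from the uniqueness proof for the Liouville metric [GM].

The improvement rests on a borderline exponent. The four-arm exponent of the mollified field is at least $2$ (Section 4). A local surgery, in the spirit of [AG] and based on the symmetry $h\mapsto-h$, raises it strictly above $2$ unless the second regularisation offers a bypass (Section 5). Every bottleneck can therefore be bypassed (Section 6). The theorem of [SS2] then identifies the limit (Section 7).

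## 2. Setting and tools

In Sections 2–6, $h$ is the field on $\mathbb D$ with covariance $-\log|z-w|$, that is, the whole-plane GFF with mean zero on the unit circle. Write $\varphi=h*\rho_\varepsilon$, and let $m(x,r)$ be the average of $h$ on $\partial B(x,r)$. We use three standard facts.

- **Scaling.** If $B(x,r)\subset\mathbb D$, then $h(x+r\,\cdot)-m(x,r)$ has the law of $h$ and is independent of $m(x,r)$.
- **Cameron–Martin.** For $\psi\in C_c^\infty(\mathbb D)$, the law of $h+\psi$ has density $\exp((h,\psi)_\nabla-\|\psi\|_\nabla^2/2)$, where $(f,g)_\nabla=\frac1{2\pi}\int\nabla f\cdot\nabla g$.
- **Local equivalence.** On a relatively compact subset of both domains, $h$ and a GFF with harmonic mean have equivalent laws.

Let $A(x;r,R)$ denote the closed annulus. A *circuit* in it is a Jordan curve in its interior that surrounds $x$.

Given a level $s$, a path is *open* if $\varphi\ge s$ on it. The *clusters* of a set are the path components of its intersection with $\{\varphi\ge s\}$. Let $\mathrm{Arm}_s(x;r,R)$ be the event that two distinct clusters of $A(x;r,R)$ cross this annulus. It implies the same event in any sub-annulus that separates the two boundary circles. By Bulinskaya's lemma, it almost surely equals the event that at least four arcs of $\{\varphi=s\}$ cross. It is therefore unchanged by $(h,s)\mapsto(-h,-s)$.

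Call $(x,r)$ *$M$-regular* for a function $F$ if $A(x;r,2r)$ contains both an *upper circuit*, on which $F>m(x,r)-M$, and a *lower circuit*, on which $F<m(x,r)+M$.

**Definition.** A *regularisation* on an open set $U\subset\mathbb D$ is a sequence of continuous functions $R_nh$, each a measurable linear function of $h$ and defined on any compact subset of $U$ for large $n$, such that:

- **(R1)** $R_nh(z)$ is determined by $h$ on $B(z,r_n)$, where $r_n\to0$.
- **(R2)** $R_n1=1$, and $R_n\psi\to\psi$ locally uniformly for smooth $\psi$.
- **(R3)** For each $p>0$ there is $M(p)$ such that, whenever $B(x,3r)\subset U$,
$$\limsup_n\mathbb P\big((x,r)\text{ is not }M(p)\text{-regular for }R_nh\big)\le p.$$

Rescaling from a ball in $U$ gives a regularisation on $\mathbb D$ with the same function $M(\cdot)$.

An *$\eta$-shadow* of a path is a path in its $\eta$-neighbourhood whose endpoints are within $\eta$ of the corresponding original endpoints.

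**Theorem 3.** *Let $\varepsilon_n\to0$ and $\varphi=h*\rho_{\varepsilon_n}$. Let $\tilde\varphi=R_nh$ be any regularisation on $U$. Fix a compact $Q\subset U$, $s\in\mathbb R$ and $\eta>0$. With probability tending to one, every path in $Q\cap\{\varphi\ge s\}$ with endpoints at least $\eta$ apart has an $\eta$-shadow in $\{\tilde\varphi\ge s\}$.*

We use the Gaussian Hölder inequality [CDP, Theorem 1]. If jointly Gaussian families satisfy $\operatorname{Var}\sum Z_k\le q\sum\operatorname{Var}Z_k$ for all linear functionals $Z_k$ of the respective families, then events $E_k$ determined by these families satisfy
$$\mathbb P\Big(\bigcap E_k\Big)\le\prod\mathbb P(E_k)^{1/q}.\tag{1}$$

**Lemma 1 (decoupling).** *Let $E_k$, $1\le k\le N$, be determined by $h$ on $\{a_k<|z-x|<b_k\}$, where $B(x,b_1)\subset\mathbb D$ and $b_{k+1}\le\theta a_k$ with $\theta<1$. Suppose $\mathbb P(h-m(x,b_k)+c\in E_k)\le p$ for all constants $c$. Then*
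$$\mathbb P\Big(\bigcap E_k\Big)\le p^{N/q},\qquad q=\frac{1+\theta}{1-\theta}.$$

*Proof.* Condition on $m(x,b_1)$ and split $h$ into its independent radial and lateral parts about $x$. In the variable $-\log|z-x|$, the radial part is a Brownian motion. The lateral Fourier modes are Ornstein–Uhlenbeck processes of rates at least $1$. Lateral functionals of annuli $j$ and $k$ therefore have correlation at most $\theta^{|j-k|}$.

Apply (1) conditionally on the radial part. Then integrate out the radial part, innermost annulus first, using its Markov property and Jensen's inequality. ∎

By scaling, the hypothesis holds for rescaled copies of an event whose probability at unit scale is at most $p$ for every level $s$. For $\theta=1/2$ we have $q=3$.

**Lemma 2 (gluing).** *Suppose finitely many paths and closed Jordan discs have connected union. Any two points of the union can be joined inside the union of the paths and the disc boundaries, after moving each point by at most the largest disc diameter. Points outside the discs need not be moved.*

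*Proof.* Successively discard paths and discs that are contained in another disc. Two remaining pieces that meet still meet when discs are replaced by their boundaries. ∎

**Lemma 3 (stability).** *Fix a compact $Q\subset\mathbb D$ and $\zeta>0$. Uniformly in $s$ and small $\varepsilon$, with probability at least $1-C\delta$ every path in $Q\cap\{\varphi\ge s\}$ has a $\zeta$-shadow in $\{\varphi\ge s+\delta\}$.*

*Proof.* Cover $Q$ by finitely many squares of diameter less than $\zeta$. Consider the finitely many increasing events that two given squares are joined by an open path within a given union of squares. Shift $h$ by $\delta$ times a cutoff function equal to $1$ near the squares. By Cameron–Martin, each probability changes by at most $C\delta$ between levels $s$ and $s+\delta$. ∎

## 3. Mollification is a regularisation

**Proposition 4.** *For each $p>0$ there is $M$ such that $(x,r)$ is $M$-regular for $\varphi$ with probability at least $1-p$, whenever $r\ge10\varepsilon$ and $B(x,3r)\subset\mathbb D$.*

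The proof uses the OSSS inequality as in [MV, DM], on a torus as in [BR]. See [FX] for related tightness results for the discrete GFF.

*Proof.* By scaling we may work modulo constants in the whole plane, with $r=1$. Let $k\ge0$ be smooth, radial and supported in $\mathbb D$, with $\int k^2=1$. Let $W$ be white noise. Then $h=X+Y$, where
$$X(z)=\int_0^1\!\!\int t^{-3/2}k((z-w)/t)\,W(dw,dt)$$
and $Y$ is an independent smooth centred Gaussian field, coming from $t>1$. The field $X_\varepsilon=X*\rho_\varepsilon$ is stationary and isotropic, has range at most $4$, and is positively associated [P].

By [KST, Theorem 1], for each aspect ratio there is an increasing homeomorphism $\Theta$ of $[0,1]$ with the following property. In any positively associated bond percolation invariant under the symmetries of $\mathbb Z^2$, the long-way crossing probability of a rectangle is at least $\Theta$ of the short-way one. Apply this on a lattice of vanishing mesh, opening the edges on which $X_\varepsilon>s-1$. We get
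$$\mathbb P(\text{long crossing in }\{X_\varepsilon>s-1\})\ge\Theta\big(\mathbb P(\text{short crossing in }\{X_\varepsilon\ge s\})\big).\tag{2}$$

*Step 1: level lines are sparse.* At $s=0$ the short crossing has probability at least $1/2$, by symmetry and duality. Hence, with probability bounded below, $A(0;10,20)$ has a circuit with $X_\varepsilon>-1$, $A(0;30,40)$ has one with $X_\varepsilon<1$, and $Y$ has bounded oscillation on $B(0,41)$.

Now apply a fixed Cameron–Martin shift. With probability bounded below, there are two circuits such that the minimum of $\varphi$ on one exceeds its maximum on the other by $1$. This event is unaffected by adding constants. By Lemma 1, $A(x;r,R)$ contains such a pair except with probability $C(r/R)^\alpha$, for some $\alpha>0$.

Condition on the event that $Y$ oscillates by less than $1/2$ on $B(x,2)$. It has positive probability and is independent of $X$. We obtain
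$$\mathbb P(\text{a level line of }X_\varepsilon\text{ crosses }A(x;r,R))\le C(r/R)^\alpha,\qquad\varepsilon\le r\le R\le1.\tag{3}$$

*Step 2: a tight threshold.* Define $X_\varepsilon$ in the same way on the torus of side $100$. Let $T$ be the supremum of the $s$ for which $\{X_\varepsilon\ge s\}$ contains a non-contractible loop. Symmetry and duality give $\mathbb P(T\ge0)\ge1/2$.

Let $2^{-J-1}<\varepsilon\le2^{-J}$. Split the noise into the layers $t\in(2^{-j-1},2^{-j}]$ for $j<J$, and a last layer $t\le2^{-J}$. Split layer $j$ into spatial blocks of side $2^{-j}$. Each layer contributes bounded variance to $X_\varepsilon(z)$, through boundedly many blocks.

Let $T^B$ be $T$ with block $B$ resampled. We claim that
$$\sum_{B\text{ in layer }j}\mathbb E|T-T^B|\le C.\tag{4}$$
The functional $T$ is increasing in $X_\varepsilon$ and commutes with adding constants. By discretising and smoothing, it is an $L^1$ limit of smooth functions of finitely many values $X_\varepsilon(z_i)$ whose partial derivatives are nonnegative and sum to $1$. For such a function, the norms of its gradients with respect to the blocks of one layer sum to at most $C$. The Gaussian $L^1$ Poincaré inequality in each block gives (4).

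To decide whether $T\ge s$, choose a uniform horizontal line and a uniform vertical line. Reveal the field on them, and follow, one $\varepsilon$-cell at a time, all components of $\{X_\varepsilon=s\}$ that meet them. The other components bound discs disjoint from the lines, so they do not affect the answer.

Unless a line passes within $2^{-j/2}$ of a given block in layer $j$, revealing that block requires a level line from distance $C2^{-j}$ to distance $2^{-j/2}$. By (3), the block is revealed with probability $\delta_B\le C2^{-cj}$. The OSSS inequality [OSSS] states that
$$\operatorname{Var}\mathbf 1_{T\ge s}\le\sum_B\delta_B\,\mathbb P(\mathbf 1_{T\ge s}\ne\mathbf 1_{T^B\ge s}).$$
Integrating over $s$ and using (4) gives $\mathbb E|T-T'|\le C$ for an independent copy $T'$. Therefore $\mathbb P(T<-M)\le C/M$.

*Step 3: circuits.* A non-contractible loop crosses, the short way, one of a fixed finite family of congruent $0.4\times2.8$ rectangles. By the square-root trick and (2), such a rectangle is crossed the long way by $\{X_\varepsilon>-M\}$ with probability tending to one as $M\to\infty$, uniformly in $\varepsilon$. Four such crossings give a circuit in $A(0;1,2)$. Adding $Y$ and subtracting the circle average changes heights by a tight amount. Lower circuits follow by symmetry. ∎

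## 4. The four-arm exponent is at least two

**Proposition 5.** *For every $\eta>0$ and all $s$,*
$$\mathbb P(\mathrm{Arm}_s(x;r,R))\le C_\eta(r/R)^{2-\eta}\qquad\text{if }r\ge10\varepsilon\text{ and }B(x,2R)\subset\mathbb D.$$

*Proof.* We differentiate a cluster count, an idea going back to [AKN].

Fix a smooth $\psi\ge0$ that equals $1$ on $A(0;3/4,3)$ and is supported in $\{1/2<|z|<4\}$. Put $\psi_{x,r}=\psi((\cdot-x)/r)$. Call $(x,r)$ *good* if it is $M$-regular for $\varphi$ and $|(h,\psi_{x,r})_\nabla|\le M$. This event is unaffected by adding constants, and its probability is close to $1$ for large $M$.

For $0.1\le a\le0.3$, let $N(a)$ be the number of clusters of $A(0;a,0.4)$ that cross it.

*Step 1: an influence bound.* Let $0.1\le a<b\le0.3$, $d=b-a$ and $10\varepsilon\le r\le d/100$. Let $\Omega$ be either $\overline B(0,0.4)$ or $A(0;a,0.4)$. Consider points $x$ of a square grid of mesh $r/4$ with $B(x,4r)\subset\Omega\cap B(0,a+d/2)$. Let $n(x,r)$ count the clusters of $\Omega\setminus B(x,r)$ that join $\partial B(x,r)$ to the outer circle. We claim that
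$$\sum_x\mathbb E\big[(n(x,r)-1)_+;\ (x,r)\text{ good}\big]\le C_M\,d^{-1}\,\mathbb EN(b).\tag{5}$$

Let $F$ be $N(b)$ minus the number of clusters of $\Omega$ that contain one of the clusters counted by $N(b)$. Then $0\le F\le N(b)$. Moreover $F$ is nondecreasing under nonnegative shifts of $h$ supported in $B(0,b-\varepsilon)$.

Suppose $(x,r)$ is good and $n(x,r)\ge2$. The upper circuit is not open, and the lower circuit meets an open path, so $|s-m(x,r)|<M$. Adding $2M\psi_{x,r}$ therefore opens the upper circuit and joins the $n(x,r)$ clusters. Subtracting $2M\psi_{x,r}$ blocks the lower circuit and keeps their outer parts disconnected. Thus
$$n(x,r)-1\le F(h+2M\psi_{x,r})-F(h-2M\psi_{x,r}).$$

Write $h=h'+\xi\psi_{x,r}$, where $\xi=(h,\psi_{x,r})_\nabla/\|\psi\|_\nabla^2$ is independent of $h'$ and has a Gaussian density $g$. Given $h'$, we have $F=f(\xi)$ with $f$ bounded and nondecreasing. The increment of $f$ over a fixed bounded interval is at most $C\int g\,df=C'\,\mathbb E[\xi f(\xi)]$. So the term of (5) at $x$ is at most $C_M\mathbb E[F\cdot(h,\psi_{x,r})_\nabla]$. The same decomposition shows that $\mathbb E[F\cdot(h,\chi)_\nabla]\ge0$ for every smooth $\chi\ge0$ supported in $B(0,b-\varepsilon)$.

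Choose a smooth $\chi\ge\sum_x\psi_{x,r}$, supported in $B(0,a+3d/4)$, with $\|\chi\|_\nabla\le C/d$. The sum in (5) is at most $C_M\mathbb E[N(b)\,|(h,\chi)_\nabla|]$. These two factors are independent, which proves (5).

*Step 2: a crude bound.* Let $E$ be an event determined by $h$ modulo constants on $B(0,0.9)$. Then
$$\mathbb E[N(a);E]\le C\varepsilon^{-1}\mathbb P(E)^{1/2}.\tag{6}$$
Indeed, $N(a)$ is at most one plus the number of solutions of $\varphi=s$ on the outer circle. Integrate out the Gaussian coefficient of a cutoff equal to $1$ on $B(0,0.9)$. By Banach's indicatrix formula, the expected number of solutions is then at most a constant times the total variation of $\varphi$ on that circle. This variation has $L^2$ norm at most $C/\varepsilon$.

*Step 3: $\mathbb EN(0.2)\le C$.* Take $\Omega=A(0;a,0.4)$ and $10\varepsilon\le r_0\le d/100$. Put $r_k=100^{-k}r_0$ for as long as $r_k\ge10\varepsilon$. Cover $I=A(0;a+d/8,a+3d/8)$ by nested grids of squares of side $r_k/4$. Call a square of generation $k$ with centre $x$ good if $(x,r_k)$ is good. Select the good squares that have no good ancestor.

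Apply Lemma 1 to the annuli of radii $r_j/4$ and $5r_j$ about a point of a given square of generation $k$. For large $M$, this square has no good ancestor with probability at most $100^{-20k}$. Hence $\mathbb E\sum_{\rm selected}r_k\le C/r_0$. Also, the event $E$ that the selected squares fail to cover $I$ has probability at most $C\varepsilon^{-2}(\varepsilon/r_0)^{20}$.

Each cluster counted by $N(a)$ crosses $I$. Off $E$, it follows that
$$\tfrac d4N(a)\le\sum_{\rm selected}r_k\,n(x,r_k).$$
Using (5) in each generation, and (6) on $E$, we get
$$\mathbb EN(a)\le Cr_0d^{-2}\,\mathbb EN(b)+Cr_0^{-2}.$$
Taking $r_0=cd^2$ with $c$ small gives
$$\mathbb EN(a)\le2^{-5}\,\mathbb EN(b)+Cd^{-4}.$$
If $cd^2<10\varepsilon$, this inequality holds by (6). Iterate it along $a_i=0.3-0.1\cdot2^{-i}$. The resulting series converges, and the remainder vanishes by (6). So $\mathbb EN(0.2)\le C$, uniformly in $\varepsilon$ and $s$.

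*Step 4: conclusion.* Use (5) with $\Omega=\overline B(0,0.4)$, $a=0.1$ and $b=0.2$. For $|x|<1/20$, the event $\mathrm{Arm}_s(x;r,1/2)$ implies $n(x,r)\ge2$. By stationarity,
$$\mathbb P\big(\mathrm{Arm}_s(0;r,1/2),\ (0,r)\text{ good}\big)\le C_Mr^2.$$
Sum this over the radii $100^kr\le r^{1-\eta/2}$. By Lemma 1, if $M=M(\eta)$ is large, the probability that none of these radii is good is at most $Cr^2$. Scaling finishes the proof. ∎

A union bound over a net gives the following consequence. If $\Gamma\subset\mathbb D$ is a compact finite union of segments and circles, and $R>0$ is fixed, then
$$\lim_{\zeta\to0}\ \limsup_{\varepsilon\to0}\ \sup_s\ \mathbb P\big(\exists y\in\Gamma:\mathrm{Arm}_s(y;\zeta,R)\big)=0.\tag{7}$$

## 5. Four-arm points can be bypassed

In this section $\tilde\varphi$ is a regularisation on $\mathbb D$, and $\kappa>0$ is a tolerance in level. Constants depend only on $\kappa$, $\rho$ and the function $M(\cdot)$.

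**Proposition 6.** *There are $c,C>0$ such that, for $r<R\le1/2$,*
$$\limsup_n\sup_s\mathbb P\big(\mathrm{Arm}_s(0;r,R),\text{ and }A(0;r,R)\text{ has no circuit in }\{\tilde\varphi>s-\kappa\}\big)\le C(r/R)^{2+c}.$$

By the symmetry $h\mapsto-h$, it suffices to prove this with circuits in $\{\tilde\varphi<s+\kappa\}$. Put $W=\{1/8<|z|<1\}$ and $G=\{1/4<|z|<3/4\}$.

**Lemma 7 (surgery).** *For each $p>0$ there are a finite set $\mathcal F\subset C_c^\infty(W)$ and a constant $M'$ with the following property. For large $n$ and every $s$, there is an event determined by $h|_W$, of probability at least $1-p$, on which:*

*(a) $|(h,\psi)_\nabla|\le M'$ for all $\psi\in\mathcal F$.*

*(b) Whatever the field is outside $W$, suppose $\mathrm{Arm}_s$ holds in a concentric annulus $\mathcal A\supset W$. Then for some $\psi\in\mathcal F$, the field $h+\psi$ still satisfies $\mathrm{Arm}_s$ in $\mathcal A$ and has a circuit in $G\cap\{\tilde\varphi<s+\kappa\}$.*

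*Proof.* The event is the intersection of (a) and the events (G1)–(G3) below. Each is arranged to fail with probability at most $p/4$.

*Step 1: separation.* By (7), choose a small $\alpha$, and then $\beta<\alpha/100$, for the event

> **(G1)** No $y\in\partial G$ satisfies $\mathrm{Arm}_s(y;\alpha,1/10)$ or $\mathrm{Arm}_s(y;4\beta,\alpha/10)$.

*Step 2: lucky crosses.* A *cross* $(P,N)$ is a pair of concentric axis-parallel rectangles, one strictly wider and the other strictly taller. The *ends* of either rectangle are its two sides that miss the other rectangle. Call the cross *lucky at height $t$* if the ends of $P$ are joined in $P\cap\{\varphi>t\}$ and the ends of $N$ are joined in $N\cap\{\tilde\varphi<t+\kappa/2\}$.

Consider concentric rectangles $S_j$, $|j|\le J$, of width $\ell(1+j/(2J))$ and height $\ell(1-j/(2J))$. Let $H_j(f)$ be the supremum of $\min f$ over horizontal crossings of $S_j$, and define $V_j(f)$ using vertical crossings. Then $H_j$ decreases in $j$ and $V_j$ increases. Planar duality gives $H_j(-f)=-V_j(f)$.

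If no two consecutive rectangles form a lucky cross, then for all $|j|<J$,
$$H_j(\tilde\varphi)\ge H_{j+1}(\varphi)+\kappa/2,\qquad V_j(\tilde\varphi)\ge V_{j-1}(\varphi)+\kappa/2.$$
Put $\Delta_H=\sum_{|j|<J}(H_j(\tilde\varphi)-H_j(\varphi))$, and define $\Delta_V$ likewise. Summing gives
$$\Delta_H\ge(J-\tfrac12)\kappa-(H_{-J}-H_J)(\varphi),\qquad\Delta_V\ge(J-\tfrac12)\kappa-(V_J-V_{-J})(\varphi).$$
The subtracted terms do not depend on $J$, and they are tight by Proposition 4 and Lemma 2.

The map $h\mapsto-h$ sends $(\Delta_H,\Delta_V)$ to $(-\Delta_V,-\Delta_H)$, so $\mathbb P(\Delta_H>0,\Delta_V>0)\le1/2$. For large $J$, a lucky cross therefore exists with probability at least $1/3$. This event is unaffected by adding constants.

Place such families of rectangles in many separated annuli about each of the points $\pm1/2$, and use Lemma 1. We obtain a deterministic finite list of crosses for the event

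> **(G2)** Each of the discs $B(\pm1/2,1/10)$ contains a lucky cross from the list.

*Step 3: designs.* Fix a finite $\beta$-net of $\partial G$. Consider any net points $\hat y_1,\hat y_2$ on the inner circle and $\hat y_1',\hat y_2'$ on the outer circle, pairwise at least $\alpha/2$ apart. Consider also any listed crosses $(P_1,N_1)$ and $(P_2,N_2)$, one in each disc. For these data fix a *design*, consisting of the following compact sets.

- Disjoint closed Jordan domains $\Omega_1,\Omega_2\subset\{0.24<|z|<0.76\}$. The interior of $\Omega_i$ contains $P_i\cup N_i$ and the closed $\beta$-discs about $\hat y_i$ and $\hat y_i'$. The part of $\partial\Omega_i$ outside the two corresponding open $2\beta$-discs is called a *fence*, and lies in $G$.
- Sets $X_i\subset\operatorname{int}\Omega_i$. Each consists of the two $\beta$-discs, the ends of $P_i$, an arc from one disc to one end, and an arc from the other disc to the other end.
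- A set $Y\subset G$, consisting of the fences, the ends of $N_1$ and $N_2$, and two arcs joining the ends of $N_1$ to those of $N_2$. Together with any crossings of $N_1$ and $N_2$, these arcs and ends contain a loop winding around $0$.

We require that $X=X_1\cup X_2$ misses $Y\cup N_1\cup N_2$, and that $Y$ misses $P_1\cup P_2$. Designs exist. Up to a homeomorphism of the annulus, the arcs of $X$ are radial, the two arcs of $Y$ are circular, and $\Omega_i$ is a thin neighbourhood of $X_i\cup P_i\cup N_i$.

There are finitely many designs. Choose $\zeta<10^{-3}$ so that, in each design, any two disjoint sets among $X_i$, $Y$, $P_i$, $N_i$, $\Omega_i$, $G^c$ and $(\operatorname{int}\Omega_i)^c$ are more than $10\zeta$ apart. Put $m=m(0,1/2)$. By Proposition 4 and (R3), choose $M$ for the event

> **(G3)** For every $z\in\zeta\mathbb Z^2\cap A(0;0.2,0.8)$ and each $F\in\{\varphi,\tilde\varphi\}$, the annulus $A(z;\zeta,2\zeta)$ has an upper circuit with $F>m-M$ and a lower circuit with $F<m+M$.

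*Step 4: shifts.* Let $M_1=2M+\kappa$. For each design and each $c_1,c_2\in\frac\kappa8\mathbb Z\cap[-M_1,M_1]$, choose a smooth $\psi$ satisfying the following bounds on the $4\zeta$-neighbourhoods of the indicated sets:
$$\begin{array}{lll}\psi\ge M_1\text{ on }X,&\psi\ge c_i\text{ on }P_i,&\psi\ge0\text{ on }G^c,\\ \psi\le-M_1\text{ on }Y,\quad&\psi\le c_i\text{ on }N_i,\quad&\psi\le0\text{ off }\operatorname{int}(\Omega_1\cup\Omega_2).\end{array}$$
Conflicting bounds concern sets more than $10\zeta$ apart, so a partition of unity produces such a $\psi$. It is compactly supported in $W$. These functions form $\mathcal F$. Choose $M'$ for (a), and take $n$ so large that $\varepsilon_n<\zeta$ and $|R_n\psi-\psi|<\kappa/8$ on $G$ for all $\psi\in\mathcal F$.

*Step 5: verification of (b).* Let $\sigma_1,\sigma_2$ be open outward crossings of $\mathcal A$ in distinct clusters. Let $y_i$ be the first point of $\sigma_i$ on the inner circle of $G$, and $y_i'$ its last point on the outer circle. By (G1), these four points are pairwise at least $\alpha$ apart. Take the design given by the nearest net points and two lucky crosses, of heights $t_1$ and $t_2$.

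Since $\sigma_1$ meets a lower circuit, $s<m+M$. If $s\le m-M$, the upper circuits along $|z|=1/2$ would be open and would join $\sigma_1$ to $\sigma_2$. Hence $|s-m|<M$. The crossings of $P_i$ and $N_i$ also meet circuits of (G3), so $m-M-\kappa/2<t_i<m+M$. We can therefore choose an admissible $c_i\in[s-t_i,\,s-t_i+\kappa/8]$. Let $\varphi'$ and $\tilde\varphi'$ be the two regularisations of the resulting field $h+\psi$.

*Two crossings survive.* We have $\varphi'\ge s$ on the part of $\sigma_i$ before $y_i$, on its part after $y_i'$, on the crossing of $P_i$, and on the upper circuits about grid points within $\zeta$ of $X_i$. By Lemma 2, these contain a $\varphi'$-open crossing of $\mathcal A$ that meets $\Omega_i$.

*They remain disconnected.* Otherwise some $\varphi'$-open path $\tau$ in $\mathcal A$ joins $\partial\Omega_1$ to $\partial\Omega_2$ outside their interiors. There $\varphi\ge\varphi'$, so $\tau$ is open for $\varphi$ as well. Each fence point is surrounded by a circuit of diameter at most $4\zeta$ on which $\varphi'<s$, so $\tau$ cannot end on a fence.

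Thus $\tau$ starts within $3\beta$ of $y_1$ or $y_1'$, and ends within $3\beta$ of $y_2$ or $y_2'$. By (G1), $\tau$ is joined by $\varphi$-open paths to both $\sigma_1$ and $\sigma_2$. This is a contradiction.

*A circuit appears.* We have $\tilde\varphi'<s+3\kappa/4$ on the crossings of $N_1,N_2$, and on the lower $\tilde\varphi$-circuits about grid points within $\zeta$ of $Y$. Every path across $\overline G$ meets one of these. By duality, $G\cap\{\tilde\varphi'<s+\kappa\}$ contains a circuit. ∎

*Proof of Proposition 6.* Let $E$ be the event that $\mathrm{Arm}_s(0;r,R)$ holds with no circuit in $\{\tilde\varphi<s+\kappa\}$. Put $N=\lfloor\log_{16}(R/r)\rfloor$. Let $I$ be the set of $k\in\{0,\dots,N-1\}$ for which the event of Lemma 7 holds in the rescaled annulus $16^{-k}RW$. By Lemma 1, for a small fixed $p$,
$$\mathbb P(|I|<N/2)\le2^Np^{N/6}\le16^{-3N}.$$

For a set of indices $S$, let $F_S$ be the event that $\mathrm{Arm}_s(0;r,R)$ holds and that $16^{-k}RG$ has a circuit in $\{\tilde\varphi<s+\kappa\}$ exactly when $k\in S$. These events are disjoint.

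On $E\cap\{S\subset I\}$, perform the surgeries at the scales $k\in S$ one after another. They have disjoint supports, so the result lies in $F_S$. There are at most $|\mathcal F|^{|S|}$ possible total shifts. By (a), Cameron–Martin and the scale invariance of the Dirichlet norm,
$$\mathbb P(E,\ S\subset I)\le C_0^{|S|}\,\mathbb P(F_S).$$
Divide by $C_0^{|S|}$ and sum over $S$:
$$\mathbb E\big[\mathbf 1_E\,(1+1/C_0)^{|I|}\big]\le\mathbb P(\mathrm{Arm}_s(0;r,R)).$$
By Proposition 5,
$$\mathbb P(E)\le16^{-3N}+C_\eta(1+1/C_0)^{-N/2}\,16^{-(2-\eta)N}.$$
The constant $C_0$ does not depend on $\eta$. Taking $\eta$ small proves the proposition. ∎

## 6. Proof of Theorem 3

Let $\mathsf S(K)$ be the statement of Theorem 3, for all $Q$, $s$ and $\eta$, but with shadows in $\{\tilde\varphi\ge s-K\}$. By Lemma 3, it suffices to prove $\mathsf S(\kappa)$ for every $\kappa>0$. Throughout, fix $R_0<\min(\eta,\operatorname{dist}(Q,\partial U))/10$.

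### 6.1 The statement holds for some finite $K$

Put $r_k=16^{-k}R_0$ and take $M$ large. By Lemma 1 and a union bound, every point $x\in r_N\mathbb Z^2$ near $Q$ has some $k\le N$ for which $(x,r_k)$ is $M$-regular for both $\varphi$ and $\tilde\varphi$. This holds with probability tending to one as $n\to\infty$ and then $N\to\infty$.

An open path with endpoints at least $\eta$ apart that passes within $r_N$ of $x$ meets the lower $\varphi$-circuit. Hence $s<m(x,r_k)+M$, and so $\tilde\varphi>s-2M$ on the upper $\tilde\varphi$-circuit. The discs bounded by these upper circuits cover the path. Lemma 2 gives $\mathsf S(2M)$.

### 6.2 Raising a path

Fix $s$ and $\delta>0$. A path is *high* if $\varphi\ge s+\delta$ on it, and a point is *low* if $\varphi<s+\delta$ there. At scale $a$, a point is *anchored* if a high path joins it to a point at distance $a/4$. Call $x$ *tame at scale $a$* if:

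1. Every $z\in B(x,50a)$ joined by an open path to a point at distance $a$ is joined by an open path in $B(z,2a)$ to an anchored point.
2. Any two anchored points joined by an open path $\sigma\subset B(x,50a)$ are joined by a high path within distance $a$ of $\sigma$.

**Lemma 8.** *Every open path $\sigma$ has an open $4a$-shadow $\sigma'$ with the following property. If $y\in\sigma'$ is low, then $\sigma$ has a low point within $4a$ of $y$, and no point of $B(y,40a)$ is tame at scale $a$.*

*Proof.* Let $z_0$ be the start of $\sigma$, and let $z_{i+1}$ be the first point after $z_i$ at distance $a$ from it. Discard the final incomplete piece.

If $z_i$ is anchored, put $w_i=z_i$. Otherwise let $w_i$ be an anchored point joined to $z_i$ by an open path in $B(z_i,2a)$, or $z_i$ itself if there is none. Then $w_i$ and $w_{i+1}$ are joined by an open path $\sigma_i\subset B(z_i,3a)$. Replace $\sigma_i$ by a high path in $B(z_i,4a)$ whenever possible, and concatenate.

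A low point $y$ of the result lies on an unreplaced $\sigma_i$. The piece of $\sigma$ from $z_i$ to $z_{i+1}$ is then not high, since otherwise it would be a replacement. If some point of $B(y,40a)$ were tame, conditions 1 and 2 would also provide a replacement. ∎

**Lemma 9.** *Let $a=10^{-2}$, $b=10^{-4}$ and $L>4/b$. There is $\delta=\delta(L)>0$ such that the following holds for all $s$ and small $\varepsilon$. On an event determined by $h$ on $\{1/L<|z|<1\}$, of probability at least $1-L^{-3}$, either $0$ is tame at scale $a$ or $\mathrm{Arm}_s(0;4/L,b)$ holds.*

*Proof.* Let $\Gamma$ be the part of the square grid of mesh $b$ lying in $A(0;2b,3/4)$. A path starting in $B(0,0.6)$ hits $\Gamma$ before moving a distance $7b$. By (7) and Lemma 3, choose $\zeta<1/L$ and then $\delta$ so that, with the required probability:

- no $y\in\Gamma$ satisfies $\mathrm{Arm}_s(y;2\zeta,b)$ or $\mathrm{Arm}_{s+\delta}(y;2\zeta,b)$;
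- every open path in $A(0;4/L,3/4)$ has a high $\zeta$-shadow.

Assume this, and assume that $\mathrm{Arm}_s(0;4/L,b)$ fails.

*Condition 1.* Stop the given path at distance $a$ from $z$. It contains a subpath that avoids $B(0,2b)$, starts at some $y\in\Gamma$, and has endpoints at least $40b$ apart. The high shadow of this subpath starts at an anchored point. The subpath and its shadow both cross $A(y;2\zeta,b)$, so they are joined there by an open path.

*Condition 2.* Stop the two anchoring paths at distance $25b$. Each meets $\Gamma$ at two points more than $10b$ apart. So we can choose $y,y'\in\Gamma$, one on each, with $|y-y'|>5b$. Join $y$ to $y'$ along the anchoring paths and $\sigma$.

If this path enters $B(0,4/L)$, join its first inward crossing of $A(0;4/L,b)$ to its last outward crossing inside that annulus. This is possible because $\mathrm{Arm}_s(0;4/L,b)$ fails. We obtain an open path in $A(0;4/L,3/4)$. Its high shadow is joined to the anchoring paths by high paths in $A(y;2\zeta,b)$ and $A(y';2\zeta,b)$. Everything stays within $30b<a$ of $\sigma$. ∎

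### 6.3 Improving the constant

Fix $\kappa>0$, and let $c$ be as in Proposition 6. Call the unit scale *successful* if the event of Lemma 9 holds and, in addition, either $\mathrm{Arm}_s(0;4/L,b)$ fails or $A(0;4/L,b)$ has a circuit in $\{\tilde\varphi>s-\kappa\}$. For large $n$, uniformly in $s$, failure has probability at most $CL^{-2-c}$.

Choose $\theta\le1/10$ so that $q=(1+\theta)/(1-\theta)$ satisfies $(2+c)/q>2$. Then choose $L$ so that
$$(L/\theta)^2\,(CL^{-2-c})^{1/q}<1.\tag{8}$$
This fixes $\delta=\delta(L)$, independently of $K$, $Q$, $s$ and $\eta$. We claim that
$$\mathsf S(K)\ \Longrightarrow\ \mathsf S(\max(K-\delta,\kappa)).\tag{9}$$

Put $R_k=(\theta/L)^kR_0$ and $r_*=R_N$. Define success at $(x,R_k)$ by rescaling $B(x,R_k)$ to $\mathbb D$. By Lemma 1, (8) and a union bound, every $x\in r_*\mathbb Z^2$ within $2R_0$ of $Q$ has a successful scale $R_k$ with $k<N$. This holds with probability tending to one as $n\to\infty$ and then $N\to\infty$.

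Let $\sigma\subset Q$ be an open path with endpoints at least $\eta$ apart. Apply Lemma 8 successively at the scales $a_k=R_k/100$, for $k=0,\dots,N-1$. The result $\sigma^*$ is an $R_0$-shadow of $\sigma$.

Suppose a grid point $x$ is within $r_*$ of a low point of $\sigma^*$. Tracing low points backwards, $x$ is within $5a_k$ of a low point of the path produced at stage $k$, for every $k$. So $x$ is tame at none of these scales. At its successful scale, Lemma 9 then forces the arm event, and hence a circuit in $\{\tilde\varphi>s-\kappa\}$. This circuit surrounds $B(x,40r_*)$ and has diameter at most $2R_0$.

Outside the balls $B(x,r_*)$ about these grid points, $\sigma^*$ is high. A last-exit decomposition gives a finite chain of such balls and high subpaths joining the endpoints of $\sigma^*$. Replace each ball by the disc bounded by its circuit. Drop the subpaths whose endpoints are less than $r_*$ apart, since both endpoints lie in one such disc. Replace the other subpaths by $r_*$-shadows in $\{\tilde\varphi\ge s+\delta-K\}$, using $\mathsf S(K)$ at level $s+\delta$.

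The union is still connected. Lemma 2 gives an $\eta$-shadow of $\sigma$ on which $\tilde\varphi\ge s-\max(K-\delta,\kappa)$. This proves (9).

Starting from Section 6.1, finitely many applications of (9) give $\mathsf S(\kappa)$. Theorem 3 follows. ∎

## 7. Proofs of Theorems 1 and 2

By scaling and local equivalence, Theorem 3 and (7) apply on compact subsets to any GFF with harmonic mean.

A conformal change of coordinates sends a regularisation to a regularisation on any relatively compact subdomain. Properties (R1) and (R2) are clear. For (R3), use local equivalence and join a bounded number of circuits of comparable radius by Lemma 2. The relevant circle averages differ by Gaussians of bounded variance.

### 7.1 Proof of Theorem 2

Take two sequences of mollifications, possibly with different kernels and in different conformal coordinates. Each is a regularisation in the coordinates of the other, so Theorem 3 applies in both directions.

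Write $Q_1<Q_2$ for the strict order on quads in [SSm], meaning that $Q_1$ is stably easier to cross. A sufficiently close shadow of a crossing of $Q_2$ contains a crossing of $Q_1$. So the probability that one excursion set crosses $Q_2$ while the other fails to cross $Q_1$ tends to zero.

The quad-crossing space is compact and metrisable, and two distinct elements are distinguished by such a pair from a countable dense family of quads. Every joint subsequential limit is therefore supported on the diagonal. The distance between the two configurations thus tends to zero in probability. This gives the Cauchy property, independence of $\rho$, and conformal invariance. ∎

### 7.2 The Schramm–Sheffield projection

From now on $h$ is a zero-boundary GFF. Let $T\subset\mathbb D$ be an equilateral triangle. Let $f:T\to\mathbb H$ be conformal, sending the midpoints of two sides to $0$ and $\infty$. Triangulate $T$ with $3^n$ edges per side. Let $P_n$ be the Dirichlet-orthogonal projection onto the piecewise linear functions vanishing on $\partial T$. Let $u_n$ be the discrete harmonic function with the boundary values $\pm\lambda$ of $u\circ f$. It converges locally uniformly to $u\circ f$.

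The first main theorem of [SS2] gives the following.

> **(SS)** The image under $f$ of the chordal zero line of $P_n(h\circ f)+u_n$ converges uniformly, in probability, to $\gamma$.

**Lemma 10.** *For each open $U\Subset T$ there is a regularisation $R_n$ on $U$ such that $\sup_U|R_nh-P_nh|\to0$ in probability, where $h$ is the zero-boundary GFF on $T$.*

*Proof.* Let $g=\chi h+\psi$, with $\chi\in C^\infty(\overline T)$ and $\psi\in C_c^\infty(T)$. For a test function $w$,
$$\mathbb E(P_ng-g,w)^2\le C\|(P_n-1)\Delta^{-1}w\|_\nabla^2.$$
Sum over an orthonormal basis of $H_0^2(T)$. By dominated convergence, $P_ng\to g$ in $H^{-2}$ in probability.

We use the interior maximum norm estimate for finite elements [SW]. Suppose $g$ is smooth on an open set $O$, and $F_n$ is piecewise linear with $F_n-g$ Dirichlet-orthogonal to all piecewise linear functions supported in $O$. Then, for $O'\Subset O$,
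$$\sup_{O'}|F_n-g|\le o(1)\|g\|_{C^2(O)}+C\|F_n-g\|_{H^{-2}(O)}.\tag{10}$$
In particular, $P_ng\to g$ locally uniformly wherever $g$ is smooth.

*Locality.* Take a smooth partition of unity $(\theta_j)$ on $U$ with small supports, and cutoffs $\chi_j$ with small supports, equal to $1$ near $\operatorname{supp}\theta_j$. Let $m_j$ be a smooth average of $h$ over $\operatorname{supp}\chi_j$. Put
$$R_nh=\sum_j\theta_j\big[m_j+P_n(\chi_j(h-m_j))\big].$$
Then $R_n1=1$. For a fixed partition, (10) applied to $(1-\chi_j)h+\chi_jm_j$ shows that $R_nh-P_nh\to0$ uniformly on $U$. It also shows that $R_n\psi\to\psi$, uniformly over bounded sets of $C^2$. Letting the supports shrink slowly with $n$ gives (R1) and (R2).

*Property (R3).* Fix a closed rectangle in $T$. With positive probability, the level line crosses a slightly longer and narrower rectangle, since SLE₄ follows any simple arc with positive probability [MW, Lemma 2.3].

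Gaussian measure is ergodic under any dense countable group of Cameron–Martin shifts. So almost surely this crossing occurs for $h+\psi$, for some $\psi$ in a fixed countable subset of $C_c^\infty(T)$. By (SS) and absolute continuity, the discrete zero line of $h+\psi$ then crosses the original rectangle, with probability tending to one. Along that line, $|P_nh|\le\lambda+|P_n\psi|$.

Hence any fixed annulus contains a circuit on which $|P_nh|\le M$, with probability tending to one as $n\to\infty$ and then $M\to\infty$. By local equivalence, this gives the bound in (R3) for each fixed ball. By compactness, it is uniform over balls of radius bounded below.

For small $r$, work with the field of Section 2. Choose a copy $T'$ of $3^{-j}T$, of side between $100r$ and $300r$, with vertices on the grid of generation $j+10$ and centre within $r/10$ of $x$. Let $P_n'$ be the projection in $T'$, and $m'$ the average of $h$ on the circumcircle of $T'$. Let $\chi$ be a rescaled fixed cutoff in $T'$, equal to $1$ on $B(x,3r)$.

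The difference of $P_n$ and $P_n'$ applied to $\chi(h-m')$ is discrete harmonic in $T'$. So (10) gives
$$R_nh-m'=P_n'(\chi(h-m'))+o(1)\quad\text{on }A(x;r,2r).$$
Rescale $T'$ to $T$. The law of $\chi(h-m')$ then does not depend on $(x,r)$, and it is absolutely continuous with respect to that of $\chi$ times the zero-boundary field. The rescaled annulus contains one of finitely many fixed annuli. Finally, $m'-m(x,r)$ has bounded variance. This proves (R3). ∎

### 7.3 Barriers

Return to $\mathbb H$ and write $h_\varepsilon=h*\rho_\varepsilon$. For a bounded real interval $I$, let $v_I$ be the bounded harmonic function equal to $-\lambda$ on $I$ and $\lambda$ on $\mathbb R\setminus I$. Let $\Gamma_I$ be the level line of $h+v_I$, obtained from the chordal one by a Möbius map. It is an SLE₄ joining the endpoints of $I$, so it is simple and meets $\mathbb R$ only there. Since $\rho$ is radial, mollification does not change harmonic functions.

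**Lemma 11.** *Let $g<v_I$ be continuous on $\mathbb H$, and let $r>0$. With probability tending to one as $\varepsilon\to0$, the following holds. If a path in $\{\operatorname{Im}z>\varepsilon,\ h_\varepsilon+g\ge0\}$ joins points on opposite sides of $\Gamma_I$, each at distance at least $r$ from $\Gamma_I$, then it passes within $r$ of an endpoint of $I$.*

*Proof.* Choose $d<r$ and a compact $Q\subset\mathbb H$ so that, with probability as close to one as we like, $Q$ contains the closed $d$-neighbourhood of $\Gamma_I$ minus the two $r$-balls about its endpoints. On $Q$ we have $v_I-g\ge\kappa$ for some $\kappa>0$.

A path violating the conclusion contains a subpath in $Q\cap\{h_\varepsilon+v_I\ge\kappa\}$ whose endpoints lie on opposite sides of $\Gamma_I$, at distance $d$ from it. Apply Theorem 3 and Lemma 10 along any sequence $\varepsilon_n\to0$. With probability tending to one, this subpath has a shadow, as close as we like, on which the projected field is at least $\kappa/2$. By (SS), the endpoints of the shadow lie on opposite sides of the zero line of that field. This is impossible. ∎

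The next lemma closes the gaps at the endpoints. Write $v_{x,r}=v_{[x-r,x+r]}$. For $x\in\mathbb R$, let $E_L(x,r)$ be the event that a path in $\{\operatorname{Im}z\ge\ell_\varepsilon,\ h_\varepsilon+v_{x,r}\ge0\}$ joins $B(x,r/L)$ to $\partial B(x,r)$.

**Lemma 12.** *For each $p\in(0,1/64)$ there is $L$ such that, for small $\varepsilon$, $\mathbb P(E_L(x,r))\le p$ for all $x$ and $r$.*

*Proof.* The probability $\pi(r)$ of this event does not depend on $x$, and it vanishes for $r<L\ell_\varepsilon$. Let $r\ge L\ell_\varepsilon$.

Consider the two curves $\Gamma_I$ with endpoints $x\pm jr/\sqrt L$, for $j=1,2$. For large $L$, with probability at least $1-p/4$ both lie in $\{2r/L<|z-x|<r/2\}$. Apply Lemma 11 to each, after scaling by $r$. The error is uniform in $r$, because $\varepsilon/r\le\varepsilon/\ell_\varepsilon\to0$.

Except with probability $p/2$, a path realising $E_L(x,r)$ thus enters $B(y_j,r/L^2)$ for an endpoint $y_j$ of each curve. Since $v_{y_j,r/L}\ge v_{x,r}$, both events $E_L(y_j,r/L)$ occur.

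These two events depend on $h$ in discs of radius $2r/L$ whose centres are at least $r/\sqrt L$ apart. Write $h(z)=(\hat h(z)-\hat h(\bar z))/\sqrt2$, with $\hat h$ a whole-plane GFF. Functionals of $h$ in the two discs are functionals of $\hat h$ of total mass zero. By the decomposition in Lemma 1, their radial parts about $y_1$ are independent, and their lateral parts have correlation at most $1/3$ for large $L$. So (1) applies with $q=4/3$, and
$$\pi(r)\le p/2+4\pi(r/L)^{3/2}.$$
Since $4p^{3/2}\le p/2$, induction gives $\pi(r)\le p$. ∎

### 7.4 Proof of Theorem 1

*The interface stays near $\gamma$.* For $t\in(0,1)$, let $\Gamma_t=\Gamma_{[-1/t,-t]}$. With $f_t(z)=(z-t)/(1-tz)$, we have $\Gamma_t=f_t(\gamma(h\circ f_t))$. As $t\to0$, $h\circ f_t\to h$ in probability, and these fields all have the same law. By Lusin's theorem, $\Gamma_t\to\gamma$ uniformly in probability.

Fix $t$ and $p$, and take $L$ from Lemma 12. Choose $r<t/(2L)$ so small that, for small $\varepsilon$, with probability at least $1-p$ the arc $\partial_+$ lies outside $\Gamma_t$ and at distance at least $r$ from it.

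Suppose $\gamma_\varepsilon$ visits a point enclosed by $\Gamma_t$, at distance at least $r$ from $\Gamma_t$. The part of $\gamma_\varepsilon$ from its preceding visit to $\overline{\partial_+}$ up to that point lies in $\{h_\varepsilon+u\ge0\}$. Since $u<v_{[-1/t,-t]}$, Lemma 11 forces this path into $B(y,r)$ for some $y\in\{-t,-1/t\}$. Since $u\le v_{y,t/2}$, the event $E_L(y,t/2)$ then occurs. The total probability is at most $3p+o(1)$.

The same argument applies on the right, after reflecting and changing sign. Letting $p$, $r$ and then $t$ tend to zero, we conclude that for every $\zeta>0$,
$$\mathbb P(\gamma_\varepsilon\text{ lies in the spherical }\zeta\text{-neighbourhood of }\gamma)\to1.\tag{11}$$

*The interface does not backtrack.* Parametrise the simple curve $\gamma$ by $[0,1]$. Assign to each point of $\gamma_\varepsilon$ the parameter of a nearest point of $\gamma$. By (11), this parameter runs from $o(1)$ to $1-o(1)$ with jumps of size $o(1)$. It remains to show that, for each $\delta>0$, it drops by $\delta$ with probability tending to zero.

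Choose a finite union of segments in $\mathbb H$ and $R>0$ with the following property. With probability as close to one as we like, every subarc of $\gamma$ of duration $\delta$ meets the segments at a point $y$ at distance more than $2R$ from its own endpoints and from $\mathbb R$.

If the parameter drops by $\delta$, two disjoint subarcs of $\gamma_\varepsilon$ follow such a subarc of $\gamma$. For any fixed $\zeta>0$ and small $\varepsilon$, they give four disjoint nodal crossings of $A(y;\zeta,R)$. Each has a negative side, so negative paths separate two of them, and $\mathrm{Arm}_0(y;2\zeta,R/2)$ holds. By (7), the probability of this tends to zero as $\varepsilon\to0$ and then $\zeta\to0$. Theorem 1 follows. ∎

**Remark.** After normalisation, the $\kappa=4$ chordal and dipolar fields with drift in [IKV] differ from $H$ by a harmonic function that vanishes on $\mathbb R$ near $0$. Near $0$ their laws are therefore equivalent to that of $H$, and Theorem 1 transfers to the initial segments of their level lines.
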